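\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\db}{\bar\partial}

\title{Sharp Weighted Estimates for the Bergman and Szeg\H{o} Projections on Strongly Pseudoconvex Domains with $C^{1,1}$ Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Bergman and Szeg\H{o} kernels of a strongly pseudoconvex domain with $C^{1,1}$ boundary, and in particular of one with $C^2$ boundary, satisfy Calder\'on--Zygmund estimates. We deduce that the two projections are bounded on weighted $L^p$ exactly for the $B_p$ and $A_p$ weights, with the sharp power $\max\{1,1/(p-1)\}$ of the characteristic. They are of weak type $(1,1)$ exactly for the $B_1$ and $A_1$ weights.
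\end{abstract}

\section{Introduction}
\subsection{The Problem}

Let $D\subset\mathbb C^n$, $n\ge2$, be a bounded domain. We call $D$ \emph{strongly pseudoconvex with $C^{1,1}$ boundary} if $D=\{\rho<0\}$, where $\rho$ is defined near $\overline D$, $\nabla\rho$ is Lipschitz and does not vanish on $bD$, and $\rho-c|z|^2$ is plurisubharmonic for some $c>0$. Every strongly pseudoconvex domain of class $C^2$ is of this kind. The Bergman projection $\mathcal B$ is the orthogonal projection of $L^2(D)$ onto its holomorphic subspace $A^2(D)$. The Szeg\H{o} projection $\mathcal S$ is the orthogonal projection of $L^2(bD)$, with surface measure, onto $H^2(bD)$, the closure of the functions holomorphic in $D$ and continuous on $\overline D$.

On smooth domains, the $L^p$ theory of these operators rests on pointwise estimates for their kernels \cite{Fef,PS}. On rougher domains such estimates have been unavailable, and one compares the projections with Cauchy--Fantappi\`e integrals, following Kerzman and Stein \cite{KS} and Ligocka \cite{Lig}. In this way Lanzani and Stein \cite{LS1,LS2} proved unweighted $L^p$ bounds, $1<p<\infty$, on $C^2$ domains. By the same route, Shi \cite{Shi} proved that the Bergman kernel with one point fixed is H\"older continuous up to a $C^{3+\alpha}$ boundary.

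The weighted theory began on the ball with B\'ekoll\'e and Bonami \cite{BB,Bek}. Sharp bounds for $\mathcal B$ are due to Pott and Reguera \cite{PR}, Rahm, Tchoundja and Wick \cite{RTW}, and, on smooth strongly pseudoconvex domains, Huo, Wagner and Wick \cite{HWW}. For finite smoothness, the strongest results we know of are the following.
\begin{itemize}
\item Wagner and Wick \cite{WW} proved that $B_p$ is sufficient for $\mathcal B$ on $C^4$ domains, and that $A_p$ is sufficient for $\mathcal S$ on $C^2$ domains. They left necessity open.
\item Stockdale and Wagner \cite{SW} proved weighted weak type $(1,1)$ bounds for $\mathcal B$ on $C^4$ domains and for $\mathcal S$ on $C^3$ domains.
\item Duong, Lanzani, Li and Wick \cite{DLLW} give a bound for $\mathcal S$ on $C^2$ domains with the power $3\max\{1,1/(p-1)\}$ of the $A_p$ characteristic, and remark that $3$ can be replaced by $2+\varepsilon$. They also allow a continuous density in the definition of $\mathcal S$, which we do not consider.
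\end{itemize}

We treat both projections at once, with the following notation:
\[
\begin{array}{c|cccccc}
 &\Pi&X&\mu&\mathcal H&\kappa&m=n+1-\kappa\\ \hline
\text{Bergman}&\mathcal B&D&\text{volume }V&A^2(D)&0&n+1\\
\text{Szeg\H{o}}&\mathcal S&bD&\text{surface measure}&H^2(bD)&1&n
\end{array}
\]
Put $\delta=-\rho$, write $\langle\partial\rho(w),\zeta\rangle=\sum_j\zeta_j\,\partial\rho/\partial w_j$, and let
\begin{align*}
d(z,w)&=|z-w|^2+|\langle\partial\rho(z),z-w\rangle|+|\langle\partial\rho(w),z-w\rangle|,\\
F(z,w)&=\delta(z)+\delta(w)+d(z,w).
\end{align*}
For $\xi\in bD$, let $T(\xi,R)=\{z\in X:d(z,\xi)<R\}$. These sets are Carleson tents if $X=D$ and non-isotropic balls if $X=bD$. A weight is a measurable function $\sigma$ on $X$ with $0<\sigma<\infty$ almost everywhere. Writing $\langle\cdot\rangle_T$ for the $\mu$-average over $T=T(\xi,R)$, set
\[
[\sigma]_p=\sup_T\langle\sigma\rangle_T\langle\sigma^{1-p'}\rangle_T^{p-1}\quad(1<p<\infty),\qquad
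[\sigma]_1=\sup_T\langle\sigma\rangle_T\|\sigma^{-1}\|_{L^\infty(T)}.
\]
The weights with $[\sigma]_p<\infty$ form the class $B_p$ if $X=D$ and the class $A_p$ if $X=bD$. These are the classes of \cite{WW}: near $bD$, the function $d$ is comparable to the quasi-metric used there on $D$, and to the square of the one used on $bD$. Bounds for $\Pi$ on $L^p_\sigma$ are understood on the dense subspace $L^2(\mu)\cap L^p_\sigma$.

\subsection{Statement of Main Results}

\begin{theorem}\label{bergman}
Let $D$ be strongly pseudoconvex with $C^{1,1}$ boundary, and let $1<p<\infty$. Then $\mathcal B$ is bounded on $L^p_\sigma(D)$ if and only if $\sigma\in B_p$, and
\begin{equation}\label{mainbound}
[\sigma]_p^{1/(2p)}\lesssim\|\mathcal B\|_{L^p_\sigma\to L^p_\sigma}\lesssim[\sigma]_p^{\max\{1,\frac1{p-1}\}},
\end{equation}
with constants independent of $\sigma$. On every such domain, the exponent on the right is the smallest possible. Moreover, $\mathcal B$ is bounded from $L^1_\sigma$ to $L^{1,\infty}_\sigma$ if and only if $\sigma\in B_1$.
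\end{theorem}

\begin{theorem}\label{szego}
All the statements of Theorem \ref{bergman} hold for $\mathcal S$ on $L^p_\sigma(bD)$, with $A_p$ and $A_1$ in place of $B_p$ and $B_1$.
\end{theorem}

To our knowledge, even the case $\sigma=1$ is new for $C^{1,1}$ domains, and the unweighted weak type bounds are new for $C^2$ domains. Both theorems come from the following estimates for the reproducing kernel $K$ of $\mathcal H$.

\begin{theorem}\label{kernel}
Let $D$ be strongly pseudoconvex with $C^{1,1}$ boundary. The Bergman and Szeg\H{o} kernels extend continuously to $\overline D\times\overline D$ minus the boundary diagonal. For some $c>0$ they satisfy:
\begin{enumerate}
\item $|K(w,v)|\lesssim F(w,v)^{-m}$.
\item If $d(w,w')\le cF(w,v)$, then
\[
|K(w,v)-K(w',v)|\lesssim\left(\frac{d(w,w')}{F(w,v)}\right)^{1/8}F(w,v)^{-m}.
\]
\item For each $\xi\in bD$ and $0<t<c$, there is $\xi'\in bD$ with $d(\xi,\xi')\approx t$ and $|K(\xi',\xi)|\gtrsim t^{-m}$.
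\end{enumerate}
\end{theorem}

We have not optimized the exponent $1/8$. The class $C^{1,1}$ in Theorem \ref{kernel} cannot be replaced by $C^{1,\alpha}$ with $0<\alpha<1$. Indeed, $\rho=|z_1|^{1+\alpha}+|z_2|^2-1$ is strictly plurisubharmonic and of class $C^{1,\alpha}$. Integrating out $z_1$ shows that the Bergman kernel on the diagonal at $(0,z_2)$ is a multiple of $(1-|z_2|^2)^{-2-2/(1+\alpha)}$, and this violates (1).

\subsection{An Outline of the Proof}

We do not use the Levi polynomial. Our auxiliary kernels are the weighted Bergman kernels $G_t$ of the \emph{larger} domains $D_t=\{\rho<t\}$, with weight $(t-\rho)^s$ for one large integer $s$. A large $s$ provides enough curvature for H\"ormander's theorem to give rapid decay of $G_t$ away from the diagonal. The twisting argument used here goes back to Donnelly and Fefferman \cite{DF}, and we follow the form given by Delin \cite{Del} and by Berndtsson and Charpentier \cite{BC}.

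On the Siegel half-space, $K$ is a multiple of $g^{-m}$ for an explicit function $g$, and $G_t$ is a multiple of $(g+t)^{-m-k}$, where $k=s+\kappa$. Thus $K$ is a multiple of $\int_0^\infty t^{k}G_t\,dt/t$. We prove an approximate version of this identity on $D$: pairing a holomorphic function with $G_t$ recovers its $k$-th normal derivative at depth $t$, up to an error that gains half a power of $\delta$. The proof combines integration by parts in the manner of Bell \cite{Bell} with a deformation of $D$ into $D_t$. It never differentiates $\nabla\rho$ more than once. Applying the result to $K$ itself gives an integral inequality, which plays the role of the Kerzman--Stein equation and can be solved by absorption.

Section \ref{sec2} proves Theorem \ref{kernel}. Section \ref{sec3} derives the weighted results from it by known real-variable methods.

\section{The Kernels on $C^{1,1}$ Domains}\label{sec2}

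\subsection{Background and Setup}

Fix a small $t_0>0$. For $0\le t\le t_0$, put
\[
D_t=\{\rho<t\},\qquad\delta_t=t-\rho,\qquad F_t(z,w)=\delta_t(z)+\delta_t(w)+d(z,w).
\]
Each $D_t$ is pseudoconvex. All implicit constants are independent of $t$ and of the points involved.

Since $\partial\rho$ is Lipschitz, $d$ is a quasi-metric, and
\[
d(z,w)\approx|z-w|^2+|\langle\partial\rho(w),z-w\rangle|\lesssim|z-w|,\qquad|\rho(z)-\rho(w)|\lesssim d(z,w).
\]
Hence $F_t(z,w)\approx\delta_t(w)+d(z,w)$ on $\overline{D_t}\times\overline{D_t}$, and $F$ satisfies a quasi-triangle inequality.

Given $w$, choose unitary coordinates in which $\partial\rho(w)$ is a nonnegative multiple of $dz_1$. If $w$ is near $bD$, then $(\rho,\operatorname{Im}z_1,z_2,\dots,z_n)$ is a bi-Lipschitz chart on a ball of fixed radius about $w$. This gives $\mu(T(\xi,R))\approx R^m$ for $R\lesssim1$, and
\begin{equation}\label{vol}
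V\{z\in D_t:d(z,w)<R,\ \delta_t(z)<h\}\lesssim R^nh\qquad(w\in\overline{D_t},\ 0<h\le R).
\end{equation}
If $w$ is far from $bD$, the set in \eqref{vol} is empty unless $R\gtrsim1$, and the bound is clear. In particular, for $\alpha>0$ and $w\in\overline D$,
\begin{equation}\label{vol2}
\int_{\{\zeta\in D:\,F(\zeta,w)<R\}}\delta^{\alpha-\kappa}\,dV\lesssim R^{m+\alpha}.
\end{equation}

\begin{lemma}\label{conv}
For $\alpha\in\{1/4,1/2\}$ and $v,w\in\overline D$,
\[
\int_DF(\zeta,v)^{-m}F(\zeta,w)^{-m}\delta(\zeta)^{\alpha-\kappa}\,dV(\zeta)\lesssim F(v,w)^{\alpha-m}.
\]
\end{lemma}
\begin{proof}
By symmetry, consider only the set where $F(\zeta,w)\le F(\zeta,v)$. There $F(\zeta,v)\gtrsim F(v,w)+F(\zeta,w)$. Decompose dyadically in $F(\zeta,w)$, and use \eqref{vol2} and $0<\alpha<m$.
\end{proof}

For $w\in D_t$, let $\Delta_t(w)$ be the polydisc centered at $w$ with radius $c_0\delta_t(w)$ in the variable $z_1$ and radius $c_0\delta_t(w)^{1/2}$ in the others. Its volume is comparable to $\delta_t(w)^{n+1}$. We fix $c_0$ so small that $\delta_t\approx\delta_t(w)$ on $\Delta_t(w)$. Then also $F_t(\cdot,\zeta)\approx F_t(w,\zeta)$ there. Let $x$ denote the affine coordinates that map $\Delta_t(w)$ onto the unit polydisc. We have $|x(z)|^2\lesssim d(z,w)/\delta_t(w)$ whenever $d(z,w)\le\delta_t(w)$.

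We measure forms on $D_t$ in the continuous metric
\[
\Theta=\delta_t^{-1}\,\ii\partial\db|z|^2+\delta_t^{-2}\,\ii\partial\rho\wedge\db\rho .
\]
The hypothesis on $\rho$ gives $\ii\partial\db(-\log\delta_t)\gtrsim\Theta$. Also $|\alpha|_\Theta\lesssim\delta_t^{1/2}|\alpha|$ for every $1$-form $\alpha$, and $|\partial\rho|_\Theta\lesssim\delta_t$. Consequently
\begin{equation}\label{forms}
|\partial\rho(w)|_{\Theta(z)}\lesssim\delta_t(z)+|z-w|\delta_t(z)^{1/2}\lesssim F_t(z,w),\qquad|dx_j|_\Theta\lesssim1\ \text{ on }\Delta_t(w).
\end{equation}

We use H\"ormander's theorem in the following form \cite{Hor,Dem}. Suppose that $\varphi$ is plurisubharmonic on $D_t$ and that $\ii\partial\db\varphi\ge A\Theta$ as currents, where $A>0$. If $\alpha$ is a $\db$-closed $(0,1)$-form for which the right side below is finite, then there is $u$ with $\db u=\alpha$ and
\begin{equation}\label{hor}
\int_{D_t}|u|^2e^{-\varphi}\,dV\le\frac{C_n}A\int_{D_t}|\alpha|_\Theta^2e^{-\varphi}\,dV .
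\end{equation}

Finally, put $d\omega=\delta^{1/2-\kappa}\,dV$. The Poisson kernel of a $C^{1,1}$ domain is $O(\delta(z)|z-\zeta|^{-2n})$; see \cite{GW}. We identify $f\in H^2(bD)$ with its Poisson integral, which is holomorphic. The bound on the Poisson kernel shows that the values of $f$ at distance $\varepsilon$ along the inner normals converge to $f$ in $L^2(bD)$ as $\varepsilon\to0$. It also gives
\begin{equation}\label{embed}
\|f\|_{L^1(\omega)}\lesssim\|f\|_{\mathcal H},
\end{equation}
an estimate that is trivial in the Bergman case. Thus, in both cases, $K_v=K(\cdot,v)\in\mathcal H$ is defined for $v\in D$, and $\|K_v\|_{\mathcal H}$ is locally bounded.

\subsection{The Main Term}

Put $M=2n+4$. Let $s\ge2M$ be an integer, depending only on $D$, that is large enough for the next two proofs. Set
\[
q=(n+1+s)/2,\qquad k=s+\kappa=2q-m,
\]
so that $M\le q\le s$. For $0<t\le t_0$, let $P_t$ be the orthogonal projection of $L^2(D_t,\delta_t^s\,dV)$ onto its holomorphic subspace, and let $G_t$ be its kernel.

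\begin{lemma}\label{twist}
Let $w\in D_t$ and $a=\pm2M$. If $u\in L^2(D_t,\delta_t^s\,dV)$ is locally Lipschitz, then
\[
\int_{D_t}|u-P_tu|^2F_t(\cdot,w)^a\delta_t^s\,dV\lesssim\int_{D_t}|\db u|_\Theta^2F_t(\cdot,w)^a\delta_t^s\,dV .
\]
\end{lemma}
\begin{proof}
Let
\[
\Lambda(z)=\delta_t(w)^2+|\langle\partial\rho(w),z-w\rangle|^2+|z-w|^4\approx F_t(z,w)^2 .
\]
By \eqref{forms}, $|\partial\Lambda|_\Theta\lesssim\Lambda$ and $0\le\ii\partial\db\Lambda\lesssim\Lambda\Theta$. So the smooth bounded function $\psi=\frac a2\log\Lambda$ satisfies $|\db\psi|_\Theta\le C$ and $\ii\partial\db\psi\ge-C\Theta$, with $C$ independent of $s$. For large $s$, the weight $\varphi=\psi-s\log\delta_t$ therefore satisfies $\ii\partial\db\varphi\ge cs\Theta$.

Put $U=u-P_tu$. The function $Ue^\psi$ is orthogonal to the holomorphic functions in $L^2(e^{-\varphi})$, so it has the least norm among functions with the same $\db$. By \eqref{hor},
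\[
\int|U|^2e^\psi\delta_t^s\le\frac Cs\int|\db u+U\db\psi|_\Theta^2e^\psi\delta_t^s\le\frac{C'}s\int\big(|\db u|_\Theta^2+|U|^2\big)e^\psi\delta_t^s .
\]
For large $s$ the last term, which is finite, can be absorbed.
\end{proof}

\begin{lemma}\label{Qlemma}
Let $Q_t=t^kG_t$. For $z\in D_t$ and $w\in\overline D$,
\begin{equation}\label{Qbound}
|Q_t(z,w)|\lesssim t^{-m}\left(\frac t{\delta_t(z)}\right)^q\left(\frac t{F_t(z,w)}\right)^M .
\end{equation}
If $\delta(w)\lesssim t$, then $Q_t(w,w)\gtrsim t^{-m}$.
\end{lemma}
\begin{proof}
Use the coordinates $x$ on $\Delta_t(w)$. Let $0\le\chi\le1$ be a fixed smooth radial function of $x$, supported in $|x|<1$ and equal to $1$ for $|x|\le1/2$. Put $u=\delta_t^{-s}\chi/\int\chi\,dV$. The mean value property gives $P_tu=G_t(\cdot,w)$, and \eqref{forms} gives $|u|+|\db u|_\Theta\lesssim\delta_t(w)^{-2q}$. By Lemma \ref{twist},
\[
\int_{D_t}|G_t(\cdot,w)|^2F_t(\cdot,w)^{2M}\delta_t^s\,dV\lesssim\delta_t(w)^{2M-2q}.
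\]
The sub-mean value inequality on $\Delta_t(z)$ now yields
\[
|G_t(z,w)|\lesssim\delta_t(z)^{-q}\delta_t(w)^{M-q}F_t(z,w)^{-M}.
\]
Since $\delta_t(w)\ge t$ and $q\ge M$, this proves \eqref{Qbound}.

For the lower bound, let $\psi=n\chi\log|x|^2\le0$. Then $\ii\partial\db\psi\ge-C\Theta$, with $C$ independent of $s$. For large $s$, we can apply \eqref{hor} with $\varphi=\psi-s\log\delta_t$ to solve $\db u=\db\chi$ with $\int|u|^2e^{-\psi}\delta_t^s\lesssim\delta_t(w)^{2q}$. Near $w$ the function $u$ is holomorphic and $e^{-\psi}$ is not integrable, so $u(w)=0$. The holomorphic function $\chi-u$ equals $1$ at $w$ and has squared norm $O(\delta_t(w)^{2q})$. Hence $G_t(w,w)\gtrsim\delta_t(w)^{-2q}$.
\end{proof}

\subsection{The Error Terms}

Choose a Lipschitz map $\nu:\mathbb C^n\to\mathbb C^n$ with
\[
\nu_j=\frac{\partial\rho/\partial\bar z_j}{2\sum_l|\partial\rho/\partial z_l|^2}
\]
on a fixed neighborhood of $bD$, and put $N=\sum_j\nu_j\,\partial/\partial z_j$. On that neighborhood $N\rho=1/2$, and the real derivative of $\rho$ in the direction $\nu$ is $1$. Define
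\[
z_\lambda=z-2\lambda\nu(z).
\]
If $t_0$ is small and $0<\lambda\le t\le t_0$, the map $z\mapsto z_\lambda$ is uniformly bi-Lipschitz and sends $\overline{D_\lambda}$ into $D$. By Taylor's formula, for $z\in\overline{D_\lambda}$ and $w\in\overline D$,
\begin{equation}\label{shift}
\delta(z_\lambda)\approx\delta_\lambda(z)+\lambda,\qquad F_t(z_\lambda,w)\approx F_t(z,w),\qquad|N\rho(z)-\tfrac12|\lesssim\delta_\lambda(z).
\end{equation}
For $f$ holomorphic in $D$, define on $\overline{D_\lambda}$ the Lipschitz functions
\[
f_{j,\lambda}(z)=\frac{d^j}{d\alpha^j}\Big|_{\alpha=0}f\big(z_\lambda+\alpha\nu(z)\big).
\]
They satisfy $\partial_\lambda f_{j,\lambda}=-2f_{j+1,\lambda}$. In the Bergman case let $b=1$. In the Szeg\H{o} case let $b\approx1$ be a Lipschitz function equal to $2|\nabla\rho|$ near $bD$.

The next proposition is the central step.

\begin{proposition}\label{key}
For $f\in\mathcal H$, $w\in\overline D$ and $0<t\le t_0$,
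\[
\left|\frac{2^s}{s!}\,b(w)\,t^kf_{k,t}(w)-\int_Xf\,\overline{Q_t(\cdot,w)}\,d\mu\right|\lesssim E_tf(w),
\]
where
\[
E_tf(w)=t^{-m}\int_D|f(\zeta)|\left(\frac t{F_t(\zeta,w)}\right)^{n+2}d\omega(\zeta).
\]
\end{proposition}

\begin{proof}
Write $H=Q_t(\cdot,w)$ and $E=E_tf(w)$. In the Szeg\H{o} case we may assume that $f\in C(\overline D)$, by density and \eqref{embed}.

Let $f^*(\zeta)$ be the average of $|f|$ over $\Delta_0(\zeta)$. The weight in $E$ is essentially constant on $\Delta_0(\zeta)$. By \eqref{vol}, the set of $\zeta$ with $z\in\Delta_0(\zeta)$ has volume $O(\delta(z)^{n+1})$. Fubini's theorem therefore gives
\begin{equation}\label{star1}
E_tf^*(w)\lesssim E.
\end{equation}
Restricting the integral defining $E$ to $\Delta_0(\zeta)$ gives
\begin{equation}\label{star2}
f^*(\zeta)\lesssim t^{-1/2}\big(F_t(\zeta,w)/t\big)^{n+2}E\qquad\text{if }\delta(\zeta)\gtrsim t.
\end{equation}
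Cauchy's estimates give $|\nabla^jf|\lesssim\delta^{-j}f^*$. Using the chain rule and $\lambda\lesssim\delta(z_\lambda)$, we find for $u=bf_{j,\lambda}$, $j\le k$, that
\begin{equation}\label{chain}
|u|+|Nu-bf_{j+1,\lambda}|+|\db u|\lesssim\delta(z_\lambda)^{-j}f^*(z_\lambda)\quad\text{a.e.\ on }D_\lambda.
\end{equation}
Next, $N\overline H=0$, and the coefficients of $N$ have bounded derivatives. For $0<\lambda<t$, $1\le j\le s$ and Lipschitz $u$, integration by parts and \eqref{shift} give
\begin{equation}\label{parts}
\frac j2\int_{D_\lambda}\delta_\lambda^{j-1}u\overline H\,dV=\int_{D_\lambda}\delta_\lambda^j(Nu)\overline H\,dV+O\Big(\int_{D_\lambda}\delta_\lambda^j|u||H|\,dV\Big).
\end{equation}
For $0\le j\le s$ and $0<\lambda\le t$, put
\[
J_j(\lambda)=\int_{D_\lambda}\delta_\lambda^j\,b\,f_{j+\kappa,\lambda}\,\overline H\,dV .
\]

\emph{Step 1: raising the power of the weight.} Let $\lambda\le t/2$, so that $\delta_t\ge t/2$ on $D_\lambda$. By \eqref{Qbound}, \eqref{shift}, the substitution $\zeta=z_\lambda$ and \eqref{star1},
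\begin{equation}\label{err}
\int_{D_\lambda}\delta(z_\lambda)^{1-\kappa}f^*(z_\lambda)|H(z)|\,dV(z)\lesssim E.
\end{equation}
Apply \eqref{parts} with $u=bf_{j-1+\kappa,\lambda}$. By \eqref{chain} and \eqref{err}, we get $\frac j2J_{j-1}(\lambda)=J_j(\lambda)+O(E)$. Hence
\[
J_0(\lambda)=\frac{2^s}{s!}J_s(\lambda)+O(E).
\]
In the Bergman case, $f(z_\lambda)\mathbf 1_{D_\lambda}\to f\mathbf 1_D$ in $L^2$, so $J_0(\lambda)\to\int_Xf\overline H\,d\mu$ as $\lambda\to0$. In the Szeg\H{o} case, $bN\rho/|\nabla\rho|=1$ on $bD_\lambda$. The divergence theorem, \eqref{chain} and \eqref{err} then give
\[
\int_{bD_\lambda}f(z_\lambda)\overline{H(z)}\,dS(z)=J_0(\lambda)+O(E),
\]
where $dS$ is surface measure. The left side tends to $\int_Xf\overline H\,d\mu$. In both cases,
\begin{equation}\label{step1}
\limsup_{\lambda\to0}\Big|\int_Xf\overline H\,d\mu-\frac{2^s}{s!}J_s(\lambda)\Big|\lesssim E.
\end{equation}

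\emph{Step 2: moving from $D$ to $D_t$.} For $0<\lambda<t$,
\[
J_s'(\lambda)=s\int_{D_\lambda}\delta_\lambda^{s-1}bf_{k,\lambda}\overline H\,dV-2\int_{D_\lambda}\delta_\lambda^sbf_{k+1,\lambda}\overline H\,dV .
\]
By \eqref{parts} and \eqref{chain} the principal terms cancel, leaving
\[
|J_s'(\lambda)|\lesssim\int_{D_\lambda}\Big(\frac{\delta_\lambda(z)}{\delta(z_\lambda)}\Big)^s\delta(z_\lambda)^{-\kappa}f^*(z_\lambda)|H(z)|\,dV(z).
\]
We have $\delta_\lambda(z)/\delta(z_\lambda)\lesssim\min\{1,\delta_t(z)/t\}$. Indeed, $\delta_t(z)\ge t/2$ if $\lambda\le t/2$, and $\delta(z_\lambda)\gtrsim t$ otherwise. Since $s\ge q$, this factor compensates for $(t/\delta_t)^q$ in \eqref{Qbound}. Therefore
\[
|J_s'(\lambda)|\lesssim t^{-m}\int_{\{\delta\ge c\lambda\}}\delta(\zeta)^{-\kappa}f^*(\zeta)\Big(\frac t{F_t(\zeta,w)}\Big)^MdV(\zeta).
\]
Integration in $\lambda$ produces a factor $O(\delta(\zeta))$, so \eqref{star1} gives $\int_0^t|J_s'|\,d\lambda\lesssim E$. By dominated convergence, $J_s$ is continuous at $\lambda=t$. Thus \eqref{step1} implies
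\begin{equation}\label{step2}
\int_Xf\overline H\,d\mu=\frac{2^s}{s!}J_s(t)+O(E).
\end{equation}

\emph{Step 3: the reproducing property on $D_t$.} Let $u=t^kbf_{k,t}$, so that $J_s(t)=P_tu(w)$. It remains to show that $U=u-P_tu$ satisfies $|U(w)|\lesssim E$. By \eqref{chain}, \eqref{shift} and \eqref{star2},
\begin{equation}\label{dbu}
\delta_t^{1/2}|\db u|\lesssim E\Big(\frac t{\delta_t+t}\Big)^{k-1/2}\Big(\frac{F_t(\cdot,w)}t\Big)^{n+2}\quad\text{on }D_t.
\end{equation}
Recall that $2k-1\ge s$ and $M=2(n+2)$. Lemma \ref{twist} with $a=-2M$, followed by \eqref{vol}, gives
\[
\int_{D_t}|U|^2F_t(\cdot,w)^{-2M}\delta_t^s\,dV\lesssim E^2t^{s-M}\int_{D_t}F_t(\cdot,w)^{-M}\,dV\lesssim E^2t^{s-M}\delta_t(w)^{n+1-M}.
\]
So the average of $|U|^2$ over $\Delta_t(w)$ is at most $CE^2(t/\delta_t(w))^{s-M}\le CE^2$. On $\Delta_t(w)$, \eqref{dbu} also gives $|\db_xU|\lesssim\delta_t^{1/2}|\db u|\lesssim E$, because $k-\frac12\ge n+2$. The Bochner--Martinelli formula in the coordinates $x$ bounds $|U(w)|$ by a constant times the sum of the $L^2$ mean of $U$ and $\sup|\db_xU|$. Hence $|U(w)|\lesssim E$.
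\end{proof}

\subsection{Proof of Theorem \ref{kernel}}

Let $v,w\in D$ and $f=K_v$. Since $Q_t(\cdot,w)\in\mathcal H$, the integral over $X$ in Proposition \ref{key} equals $\overline{Q_t(v,w)}$. By \eqref{Qbound},
\begin{equation}\label{deriv}
t^k|f_{k,t}(w)|\lesssim t^{-m}\Big(\frac t{t+F(v,w)}\Big)^M+E_tf(w).
\end{equation}
For $0<\tau\le t_0$, Taylor's formula along the segment from $w_\tau$ to $w$ reads
\begin{equation}\label{taylor}
f(w)=\Sigma_\tau f(w)+\frac{2^k}{(k-1)!}\int_0^\tau t^kf_{k,t}(w)\,\frac{dt}t,\qquad\Sigma_\tau f=\sum_{j<k}\frac{(2\tau)^j}{j!}f_{j,\tau}.
\end{equation}
We will also use the elementary bound
\begin{equation}\label{tint}
\int_0^\tau t^{-m}\Big(\frac t{t+R}\Big)^{n+2}\frac{dt}t\lesssim R^{-m}\min\{1,\tau/R\}.
\end{equation}

\begin{proof}[Proof of (1)]
Take $\tau=t_0$. The points $w_{t_0}$ lie in a fixed compact subset of $D$, so $|\Sigma_{t_0}f(w)|\lesssim\|f\|_{L^1(\omega)}$. Since $F$ is bounded, \eqref{deriv}--\eqref{tint} give
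\begin{equation}\label{ineq}
|K(w,v)|\lesssim F(w,v)^{-m}+\int_D|K(\zeta,v)|F(\zeta,w)^{-m}\,d\omega(\zeta).
\end{equation}

We first obtain a crude bound. With $r=1+1/(4m)$, \eqref{vol2} shows that $\sup_w\int F(\cdot,w)^{-mr}d\omega<\infty$. By Young's inequality, the symmetric kernel $F^{-m}$ maps $L^{p_1}(\omega)$ to $L^{p_2}(\omega)$ whenever $0\le1/p_1-1/p_2\le1-1/r$. Using \eqref{ineq} finitely many times, starting from \eqref{embed}, we find
\[
\sup_D|K_v|\lesssim\delta(v)^{-m}+\|K_v\|_{\mathcal H}.
\]
Thus $Y(v)=\sup_wF(w,v)^m|K(w,v)|$ is finite for each $v\in D$. Also, by Hermitian symmetry, $|K(\zeta,v)|\le C_\varepsilon$ for all $v\in D$ when $\delta(\zeta)\ge\varepsilon$.

Now split the integral in \eqref{ineq} at $\delta(\zeta)=\varepsilon$. The part where $\delta\ge\varepsilon$ is bounded by a constant depending only on $\varepsilon$. In the other part, use $\delta^{1/2}\le\varepsilon^{1/4}\delta^{1/4}$ and Lemma \ref{conv} with $\alpha=1/4$. We obtain
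\[
Y(v)\le C_\varepsilon'+C\varepsilon^{1/4}Y(v).
\]
For small $\varepsilon$, this bounds $Y(v)$ independently of $v$.
\end{proof}

\begin{proof}[Proof of (2)]
Put $R=F(w,v)$, $h=d(w,w')\le cR$ and $\tau=\sqrt{hR}$. For small $c$, we have $\tau\le t_0$ and $F(w',v)\approx R$. In \eqref{tint} we may replace $\min\{1,\tau/R\}$ by $(\tau/R)^{1/4}$. Since $\delta(\zeta)\le F(\zeta,w)$, part (1) and Lemma \ref{conv} give
\[
\int_0^\tau E_tf(w)\frac{dt}t\lesssim\tau^{1/4}\int_DF(\zeta,v)^{-m}F(\zeta,w)^{-m}\delta^{1/4-\kappa}\,dV\lesssim\tau^{1/4}R^{1/4-m}.
\]
By \eqref{deriv} and \eqref{taylor}, it follows that at both $w$ and $w'$
\[
|f-\Sigma_\tau f|\lesssim(\tau/R)^{1/4}R^{-m}=(h/R)^{1/8}R^{-m}.
\]

It remains to compare the two Taylor sums. On $\Delta_0(w_\tau)$ we have $|f|\lesssim R^{-m}$, by (1). Moreover, $\delta(w_\tau)\gtrsim\tau$ and $d(w_\tau,w'_\tau)\lesssim h+\tau h^{1/2}$. In the coordinates of this polydisc, therefore,
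\[
|x(w'_\tau)|\lesssim(h/\tau+h^{1/2})^{1/2}\lesssim(h/\tau)^{1/4}=(h/R)^{1/8}.
\]
Together with $|\nu(w)-\nu(w')|\lesssim h^{1/2}$, Cauchy's estimates give $|\Sigma_\tau f(w)-\Sigma_\tau f(w')|\lesssim(h/R)^{1/8}R^{-m}$. This proves (2) in $D$.

By symmetry, the same estimate holds in the second variable. Hence $K$ extends continuously to $\{F>0\}\subset\overline D\times\overline D$, and (1) and (2) persist there.
\end{proof}

\begin{proof}[Proof of (3)]
Apply Proposition \ref{key} with $f=K_v$ and $w=\xi$. Since $F_t(\zeta,\xi)\approx F(\zeta,\xi_t)$, part (1) and Lemma \ref{conv} with $\alpha=1/2$ give $E_tK_v(\xi)\lesssim t^{1/2-m}$, uniformly in $v$. Let $v\to\xi$ and use $Q_t(\xi,\xi)\gtrsim t^{-m}$. For small $t$ we get
\[
t^k|(K_\xi)_{k,t}(\xi)|\gtrsim t^{-m},\qquad\text{where }K_\xi=K(\cdot,\xi).
\]
By Cauchy's estimate in one variable, there is a point $y=\xi_t+\alpha\nu(\xi)$ with $|\alpha|=t$ and $|K(y,\xi)|\gtrsim t^{-m}$. Put $\ell_\xi(z)=\langle\partial\rho(\xi),z-\xi\rangle$. Then $\delta(y)\approx|\ell_\xi(y)|\approx d(y,\xi)\approx t$. Consider the holomorphic function
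\[
\Gamma(z)=K(z,\xi)\,\big(\ell_\xi(z)/t\big)^{m+1}\,t^mQ_t(z,y).
\]
By (1) and Lemma \ref{Qlemma}, $|\Gamma(y)|\gtrsim t^{-m}$, and on $\overline D$
\[
|\Gamma(z)|\lesssim t^{-m}\,\frac{F(z,\xi)}t\Big(1+\frac{F(z,\xi)}t\Big)^{-M}.
\]
In particular, $\Gamma$ is continuous on $\overline D$. By the maximum principle, $|\Gamma(\xi')|\gtrsim t^{-m}$ for some $\xi'\in bD$. The last bound forces $d(\xi',\xi)\approx t$, and then $|K(\xi',\xi)|\gtrsim|\Gamma(\xi')|\gtrsim t^{-m}$.
\end{proof}

\section{The Weighted Estimates}\label{sec3}

We write $\sigma(Y)=\int_Y\sigma\,d\mu$ and, for $p>1$, $\sigma'=\sigma^{1-p'}$.

\subsection{The Szeg\H{o} Projection}

\begin{proposition}\label{upS}
The upper bound in \eqref{mainbound} holds for $\mathcal S$. If $\sigma\in A_1$, then $\mathcal S$ maps $L^1_\sigma$ to $L^{1,\infty}_\sigma$.
\end{proposition}
\begin{proof}
For $f\in L^2(bD)$ and $z\in D$, we have $\mathcal Sf(z)=\int K(z,w)f(w)\,d\mu(w)$. Letting $z$ tend to $bD$ along the normals extends this formula to almost every $z\in bD$ outside the support of $f$. On $bD$ we have $F=d$. By Theorem \ref{kernel}, $\mathcal S$ is therefore an $L^2$-bounded Calder\'on--Zygmund operator on the space of homogeneous type $(bD,d,\mu)$. The $A_2$ theorem in such spaces (\cite{AV}; see also \cite[Theorem 6.1]{Lor}) states that such an operator has norm $O([\sigma]_p^{\max\{1,1/(p-1)\}})$ on $L^p_\sigma$.

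If $\sigma\in A_1$, then Theorem \ref{kernel}(2) and a dyadic decomposition give
\[
\int_{d(z,w)>Cd(w,w')}|K(z,w)-K(z,w')|\sigma(z)\,d\mu(z)\lesssim[\sigma]_1\sigma(w)
\]
for almost every $w$. With the $L^2_\sigma$ bound, the classical Calder\'on--Zygmund decomposition yields the weak type estimate.
\end{proof}

\subsection{The Bergman Projection}

We follow the dyadic method of \cite{PR,RTW,HWW}. By \cite{HK}, there are $\theta\in(0,1)$ and finitely many systems of dyadic cubes on $(bD,d)$ with the following properties. A cube of generation $j$ contains, and is contained in, a ball of radius comparable to $\theta^j$. Every ball of small radius $R$ lies in a cube of one of the systems with $\theta^j\approx R$.

Near $bD$ the nearest point projection $\pi$ is defined, and normal coordinates are bi-Lipschitz. Fix a large $j_0$. To each cube of generation $j\ge j_0$, attach the dyadic tent
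\[
I=\{z\in D:\pi(z)\text{ lies in the cube},\ \operatorname{dist}(z,bD)<\theta^j\}.
\]
Add $D$ itself to each system as its largest tent. Let $W_I$ be $I$ with its children removed. Within one system the sets $W_I$ partition $D$, and $V(W_I)\approx V(I)$. Each $I$ lies in some $T(\xi,R)$ of comparable volume. Any $z,w\in D$ lie in a common tent $I$, from one of the systems, with $V(I)\lesssim F(z,w)^{n+1}$. By Theorem \ref{kernel}(1), $|\mathcal Bf|$ is therefore dominated by a finite sum of functions $\mathcal A|f|$, where
\[
\mathcal Af=\sum_I\langle f\rangle_I\mathbf 1_I
\]
and $I$ runs over one system.

\begin{proposition}\label{upB}
The upper bound in \eqref{mainbound} holds for $\mathcal A$, and hence for $\mathcal B$. If $\sigma\in B_1$, both operators map $L^1_\sigma$ to $L^{1,\infty}_\sigma$.
\end{proposition}
\begin{proof}
We use the computation of Moen \cite{Moen}. Let $p\ge2$. Since $V(I)\lesssim V(W_I)\le\sigma(W_I)^{1/p}\sigma'(W_I)^{1/p'}$,
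\[
\frac{\sigma(I)\sigma'(I)}{V(I)}\lesssim[\sigma]_pV(I)^{p-1}\sigma'(I)^{2-p}\lesssim[\sigma]_p\,\sigma'(W_I)^{1/p}\sigma(W_I)^{1/p'}.
\]
Let $\mathcal M_\sigma$ and $\mathcal M_{\sigma'}$ be the dyadic maximal operators for the measures $\sigma\,dV$ and $\sigma'\,dV$. Their norms on the corresponding Lebesgue spaces do not depend on the measure. For $f,g\ge0$, H\"older's inequality and the disjointness of the $W_I$ give
\[
\int\mathcal A(f\sigma')g\sigma\,dV\lesssim[\sigma]_p\|\mathcal M_{\sigma'}f\|_{L^p_{\sigma'}}\|\mathcal M_\sigma g\|_{L^{p'}_\sigma}\lesssim[\sigma]_p\|f\|_{L^p_{\sigma'}}\|g\|_{L^{p'}_\sigma}.
\]
The case $p<2$ follows by duality, since $[\sigma']_{p'}=[\sigma]_p^{1/(p-1)}$.

Now let $\sigma\in B_1\subset B_2$, $f\ge0$ and $\lambda>0$. Let $\Omega$ be the union of the maximal tents with $\langle f\rangle_I>\lambda$. Then $\sigma(\Omega)\lesssim[\sigma]_1\|f\|_{L^1_\sigma}/\lambda$, so we may assume $\Omega\ne D$. These maximal tents, together with the sets $W_I$ disjoint from $\Omega$, partition $D$. Let $g$ be obtained by averaging $f$ over each piece of this partition. Then $g\lesssim\lambda$, $\|g\|_{L^1_\sigma}\lesssim[\sigma]_1\|f\|_{L^1_\sigma}$, and $\mathcal Af=\mathcal Ag$ outside $\Omega$. The $L^2_\sigma$ bound gives
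\[
\sigma\{\mathcal Ag>\lambda\}\lesssim[\sigma]_1^2\lambda^{-2}\|g\|^2_{L^2_\sigma}\lesssim[\sigma]_1^3\|f\|_{L^1_\sigma}/\lambda.\qedhere
\]
\end{proof}

\subsection{Necessity and Sharpness}

We return to treating both projections together. By parts (2) and (3) of Theorem \ref{kernel}, there is a small $\eta>0$ with the following property. For $\xi\in bD$ and small $t$, the sets $T=T(\xi,\eta t)$ and $T'=T(\xi',\eta t)$ satisfy
\begin{equation}\label{pair}
d\approx t\quad\text{and}\quad|K-K(\xi',\xi)|\le\tfrac12|K(\xi',\xi)|\quad\text{on }T'\times T,\qquad|K(\xi',\xi)|\approx t^{-m}.
\end{equation}
For small scales, the next proof is the usual two-ball argument, as in \cite{Bek,HWW}.

\begin{proposition}\label{nec}
Let $1\le p<\infty$. If $\Pi:L^p_\sigma\to L^{p,\infty}_\sigma$ is bounded with norm $A$, then $[\sigma]_p^{1/(2p)}\lesssim A$.
\end{proposition}
\begin{proof}
For $Y\subset X$, put $a(Y)=\sigma(Y)^{1/p}$ and $a'(Y)=\|\sigma^{-1/p}\|_{L^{p'}(Y)}$. Then $\mu(Y)\le a(Y)a'(Y)$. We must show that $a(T)a'(T)\lesssim A^2\mu(T)$ for all $T=T(\xi,R)$.

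Suppose that $Y$ and $Y'$ have positive measure and disjoint closures, and that $|K-K_0|\le|K_0|/2$ on $Y\times Y'$ for a constant $K_0\ne0$. If $f\ge0$ is bounded and supported in $Y'$, then $|\Pi f|\ge\frac12|K_0|\int f\,d\mu$ on $Y$. Apply the weak type bound and take the supremum over such $f$ with $\|f\|_{L^p_\sigma}\le1$. Together with Hermitian symmetry, this gives
\begin{equation}\label{test}
a(Y)a'(Y')\lesssim A/|K_0|,\qquad a(Y')a'(Y)\lesssim A/|K_0|.
\end{equation}
For the pair in \eqref{pair}, multiplying these inequalities gives $a(T)a'(T)\mu(T')\lesssim A^2t^{2m}$. This settles all small radii.

For the remaining radii it suffices to show that $a(X)a'(X)\lesssim A^2$. Let $z,w\in\overline X$. The function $K(\cdot,z)$ is not identically zero, because $K(z,z)>0$ if $z\in D$, and by Theorem \ref{kernel}(3) if $z\in bD$. Multiply $K(\cdot,z)K(\cdot,w)$ by $\ell_z^{m+1}$ if $z\in bD$, and by $\ell_w^{m+1}$ if $w\in bD$. The product is holomorphic, not identically zero, and continuous on $\overline D$. It vanishes at $z$ or $w$ when that point lies on $bD$. By the maximum principle, there is $y\in bD\setminus\{z,w\}$ with $K(y,z)K(y,w)\ne0$.

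Choose small neighborhoods of $z$, $w$ and $y$, and let $Y_z$, $Y_w$ and $Y$ be their intersections with $X$. By continuity of $K$ and \eqref{test},
\[
a(Y_z)a'(Y_w)\mu(Y)\le a(Y_z)a'(Y)\,a(Y)a'(Y_w)\le C_{z,w}A^2 .
\]
By compactness, $X$ has a finite partition such that the product of any two pieces lies in one of finitely many sets $Y_z\times Y_w$. None of these choices depends on $\sigma$. Summing over the pieces completes the proof.
\end{proof}

Sharpness follows by testing on power weights, as in Buckley \cite{Buc} and in \cite{PR}.

\begin{proposition}\label{sharp}
For $1<p<\infty$, there are weights with $[\sigma]_p$ finite and arbitrarily large for which $\|\Pi\|_{L^p_\sigma\to L^p_\sigma}\gtrsim[\sigma]_p^{\max\{1,1/(p-1)\}}$.
\end{proposition}
\begin{proof}
By duality we may assume $p\le2$. Fix $\xi\in bD$ and $0<\varepsilon\le1/4$. Let $f=d(\cdot,\xi)^{-m(1-\varepsilon)}$ and $\sigma=f^{1-p}$, so that $\sigma'=f$. Since $\mu(T(\xi,R))\approx R^m$, we have $\int_{T(\xi,R)}f\,d\mu\approx R^{m\varepsilon}/\varepsilon$. It follows that $[\sigma]_p\approx\varepsilon^{1-p}$ and $\|f\|_{L^p_\sigma}^p\approx1/\varepsilon$.

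Let $T_j,T_j'$ be the sets in \eqref{pair} for $t_j=L^{-j}$, $j\ge1$. Here $L$ is a constant so large that the $T_j'$ are disjoint. By \eqref{pair}, applied to truncations of $f$,
\[
|\Pi(f\mathbf 1_{T_j})|\gtrsim\varepsilon^{-1}t_j^{-m(1-\varepsilon)}\quad\text{on }T_j'.
\]
On the other hand, $\|f\mathbf 1_{X\setminus T_j}\|_{L^2}^2\lesssim t_j^{m-2m(1-\varepsilon)}$. Since $\Pi$ is a contraction on $L^2$, we have $|\Pi(f\mathbf 1_{X\setminus T_j})|\lesssim t_j^{-m(1-\varepsilon)}$ on at least half of $T_j'$. For small $\varepsilon$, therefore, $|\Pi f|\gtrsim f/\varepsilon$ on half of each $T_j'$, and
\[
\|\Pi f\|_{L^p_\sigma}^p\gtrsim\varepsilon^{-p}\sum_jt_j^{m\varepsilon}\gtrsim\varepsilon^{-p-1}.
\]
Thus the norm of $\Pi$ is at least $c/\varepsilon\approx[\sigma]_p^{1/(p-1)}$.
\end{proof}

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of Theorems \ref{bergman} and \ref{szego}]
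Propositions \ref{upS} and \ref{upB} give the upper bounds and the sufficiency of the weight conditions. Proposition \ref{nec} gives their necessity, including the case $p=1$, and the lower bound in \eqref{mainbound}. Proposition \ref{sharp} shows that the upper exponent is optimal.
\end{proof}

\end{document}
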